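# Sharp tail estimates for Rademacher random multiplicative sums: moderate deviations and a Pareto phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Rademacher random multiplicative function and let $S_x=x^{-1/2}\sum_{n\le x}f(n)$. Harper (2019, 2020) determined the moments of $S_x$ up to constant factors. The probability that $|S_x|$ exceeds a level $\lambda$ growing with $x$ has been known, at best, up to powers of $\log\log x$. We obtain an asymptotic formula for this probability for every $\lambda$ between $\exp\{(\log\log\log x)^3\}$ and an arbitrary power of $\log x$. When $\lambda=(\log x)^{o(1)}$, the formula is fully explicit. When $\lambda=(\log x)^\theta$, there are three further regimes, separated by $\theta_1=(\sqrt5-1)/2$ and $\theta_2=\sqrt5-1/2$. Between these thresholds the tail is asymptotically Pareto with index $1+\sqrt5$, and at each threshold the leading constant is halved. The proofs adapt a method developed for the exceedance times of perpetuities.

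*AMS subject classifications.* Primary 11K65; secondary 60F10, 60G57.

## 1 Introduction

Wintner (1944) introduced random multiplicative functions as a model for the Möbius function. They have since become a meeting point for the study of character sums, the zeta function and multiplicative chaos. In Wintner's model, now called the Rademacher model, the values $f(p)$ at the primes are independent uniform signs, $f(n)=\prod_{p\mid n}f(p)$ for squarefree $n$, and $f(n)=0$ otherwise. Put
$$S_x=\frac1{\sqrt x}\sum_{n\le x}f(n),\qquad L=\log x,\qquad \ell=\log\log x .$$
A basic problem is to determine
$$\mathbb P\{|S_x|>\lambda\}\quad\text{as }x\to\infty,\ \lambda=\lambda(x)\to\infty. \tag{1.1}$$

Although $\mathbb E S_x^2\to6/\pi^2$, Harper (2020) showed that the typical size of $S_x$ is $\ell^{-1/4}$. Harper (2019) then found the order of $\mathbb E|S_x|^{2q}$ for $q\ge1$ and discovered a transition at the golden ratio. He deduced that
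$$\mathbb P\{|S_x|\ge\lambda\}\ll\lambda^{-2}e^{-(\log\lambda)^2/\ell},\qquad 2\le\lambda\le\sqrt L. \tag{1.2}$$
A further upper bound and a lower bound appear in Harper (2020). As he observes, these estimates describe the tail up to factors $\ell^{O(1)}$.

Subsequent work has mainly concerned typical and almost sure behavior. For the Steinhaus model, in which $f(p)$ is uniform on the unit circle, Gorodetsky and Wong (2025) identified the limit law; see also Hardy (2025). Sharp almost sure upper bounds were obtained by Durkan and Pearce-Crump (2026) and Verreault (2026). Low moments of the completely multiplicative sign model were found by Atherfold, Gerspach and Hamdan (2026). In neighboring models, the tails of Gaussian multiplicative chaos were determined by Rhodes and Vargas (2019) and Wong (2019). Critical and supercritical moments for circular ensembles were evaluated by Keating and Wong (2022), Assiotis and Najnudel (2026), and Chhaibi et al. (2026). To our knowledge, even the order of magnitude of (1.1) has remained open in the ranges considered below.

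Our aim is an asymptotic formula for (1.1). We show first that, if $(\log\ell)^3\le\log\lambda=o(\ell)$, then
$$\mathbb P\{|S_x|>\lambda\}\sim\frac{6}{\pi^{5/2}\sqrt\ell}\,\lambda^{-2}e^{-(\log\lambda)^2/\ell}. \tag{1.3}$$
Thus (1.2) is too large by exactly a factor of order $\sqrt\ell$. We then show that, for fixed $\theta>0$,
$$\mathbb P\{|S_x|>L^\theta\}\sim\begin{cases}C(\theta)\,\ell^{-1/2}L^{-I(\theta)},&\theta\notin[\theta_1,\theta_2],\\ \tfrac12C_*L^{-I(\theta)},&\theta\in\{\theta_1,\theta_2\},\\ C_*L^{-I(\theta)},&\theta\in(\theta_1,\theta_2),\end{cases} \tag{1.4}$$
for positive constants $C(\theta)$ and $C_*$. The rate function $I$ is linear on $[\theta_1,\theta_2]$ and quadratic on either side. The estimates are uniform, and they include the crossovers at both thresholds.

The method is that of Buraczewski, Collamore, Damek and Zienkiewicz (2016), who studied the time at which a perpetuity first exceeds a high level. They cut the sequence at a time before which an exceedance is improbable. What remains is the exponential of a random walk multiplied by an independent factor. The estimate of Petrov (1965) is then applied conditionally on that factor, and the constant emerges as a limit of normalized moments. At the exponent of Kesten (1973) and Goldie (1991), the normal density in Petrov's estimate is integrated against an asymptotically flat measure. This produces a pure power and a factor $1/2$.

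The connection with (1.1) can be described informally as follows. By Perron's formula, $S_x$ is an integral of a random Euler product. Bias the law by the squared modulus of this product at a frequency $t$, and split the mean square of the product according to the distance from $t$. The result is a perpetuity with about $\ell$ terms. Ruling out its early exceedances shows that a large value of $S_x$ comes from a single short window of frequencies, on which the small primes act as one factor. For a window at $t=e^{-s}$, the logarithm of the Euler product has variance about $(\ell+s)/2$. Below $\theta_1$ the relevant windows have $s=O(1)$, and above $\theta_2$ they have $s\approx\ell$. In between, the normal density is integrated against a flat measure on $0\le s\le\ell$.

Several other ingredients are borrowed. Conditioning on the small primes, followed by hypercontractivity, comes from Harper (2019). So does the use of Hölder's inequality with different exponents for small and large primes. Gaussian approximation of Euler products is due to Saksman and Webb (2020). Biasing at a random point goes back to Kahane and Peyrière (1976), and was used for tail estimates by Rhodes and Vargas (2019).

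The results are stated in Section 2. Section 3 treats the moderate deviations, and Section 4 treats the three remaining regimes.

## 2 Statement of results

### 2.1 Moments and thresholds

Throughout, $a=\log\lambda$ and $\theta=a/\ell$. Set
$$q_0=\frac{1+\sqrt5}2,\qquad\theta_1=q_0-1,\qquad\theta_2=2q_0-\frac32,\qquad\Lambda(q)=\max\{(q-1)^2,\ q(2q-3)\}.$$
The two expressions in $\Lambda$ agree at $q_0$, where both equal $2-q_0$. We use Theorem 2 of Harper (2019) in the following form: for fixed $Q$, uniformly in $1\le q\le Q$,
$$\mathbb E|S_x|^{2q}\asymp\big(1+\min\{\ell,|q-q_0|^{-1}\}\big)L^{\Lambda(q)}. \tag{2.1}$$
Our constants are expressed through
$$\mathcal C(q)=\lim_{x\to\infty}\frac{\mathbb E|S_x|^{2q}}{L^{\Lambda(q)}}\quad(q>1,\ q\ne q_0),\qquad\mathcal C(q_0)=\lim_{x\to\infty}\frac{\mathbb E|S_x|^{2q_0}}{\ell L^{2-q_0}}. \tag{2.2}$$
These limits exist by Lemma 4.2 below, and they are positive and finite by (2.1). We write $\Phi$ for the standard normal distribution function.

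### 2.2 Main results

We begin with the moderate deviations.

**Theorem 2.1.** *Uniformly for $(\log\ell)^3\le a\le\ell^{3/5}$,*
$$\mathbb P\{|S_x|>\lambda\}=\frac6{\pi^2}\,\frac{\lambda^{-2}e^{-a^2/\ell}}{\sqrt{\pi\ell}}\,(1+o(1)). \tag{2.3}$$

Up to the first threshold, only the constant changes.

**Theorem 2.2.** *Suppose that $a\ge\ell^{3/5}$ and $(\theta_1-\theta)\sqrt\ell\to\infty$. Then, with $q=1+\theta$,*
$$\mathbb P\{|S_x|>\lambda\}=\frac{\mathcal C(q)}{2q}\,\frac{\lambda^{-2}e^{-a^2/\ell}}{\sqrt{\pi\ell}}\,(1+o(1)). \tag{2.4}$$
*Moreover, $\mathcal C(q)\to12/\pi^2$ as $q\downarrow1$. Hence (2.3) holds whenever $(\log\ell)^3\le a=o(\ell)$.*

Next we consider the Pareto phase, together with its two boundaries.

**Theorem 2.3.** *Fix $b>0$. Uniformly for $\theta_1\ell-b\sqrt\ell\le a\le\theta_2\ell+b\sqrt\ell$,*
$$\mathbb P\{|S_x|>\lambda\}=\frac{\mathcal C(q_0)}{\sqrt5\,q_0}\,\frac{L^{2-q_0}}{\lambda^{1+\sqrt5}}\left\{\Phi\Big(\frac{a-\theta_1\ell}{\sqrt{\ell/2}}\Big)-\Phi\Big(\frac{a-\theta_2\ell}{\sqrt\ell}\Big)\right\}(1+o(1)).$$

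Beyond the second threshold, the factor $\ell^{-1/2}$ returns.

**Theorem 2.4.** *Suppose that $\theta$ is bounded and $(\theta-\theta_2)\sqrt\ell\to\infty$. Then, with $q=(2\theta+3)/4$,*
$$\mathbb P\{|S_x|>\lambda\}=\frac{\mathcal C(q)}{2q}\,\frac{L^{-2q^2}}{\sqrt{2\pi\ell}}\,(1+o(1)).$$

**Remark 2.1.** By passing to subsequences, the four theorems cover every choice of $\lambda(x)$ with $(\log\ell)^3\le\log\lambda=O(\ell)$. We make no claim outside this range. They give (1.4), where $I(\theta)$ equals
$$\theta^2+2\theta,\qquad 2q_0\theta-(2-q_0),\qquad(2\theta+3)^2/8$$
on $(0,\theta_1]$, $[\theta_1,\theta_2]$ and $[\theta_2,\infty)$, respectively.

**Remark 2.2.** For integer $q\ge2$, the constant $\mathcal C(q)$ was evaluated by Harper, Nikeghbali and Radziwiłł (2015) and by Heap and Lindqvist (2016). This determines the constant in Theorem 2.4 at $\theta=5/2,9/2,\dots$. The limit $12/\pi^2$ in Theorem 2.2 is twice $\lim\mathbb ES_x^2$. The factor $2$ comes from the reflection principle.

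## 3 Proof of Theorem 2.1

### 3.1 Preliminary estimates

The estimates of this subsection will also be used in Section 4. Fix $Q\ge2$, let $1\le q\le Q$, and write
$$\delta=q-1,\qquad\mathcal N=L^{\Lambda(q)},\qquad k=\log\ell.$$
The constants $c,C>0$ depend only on $Q$. We write $X\lesssim Y$ if $X\le\ell^CY$ for large $x$. A quantity is *negligible* if it is $O(e^{-c\ell^2})$. It remains so after multiplication by a fixed power of $L$.

We use the prime number theorem with error $O(ye^{-c\sqrt{\log y}})$, and two hypercontractive inequalities. For $r\ge2$ and real $a_n$, Bonami (1970) gives
$$\Big\|\sum a_nf(n)\Big\|_r^2\le\sum(r-1)^{\omega(n)}a_n^2,$$
where $\omega(n)$ is the number of prime factors of $n$. For $X$ in the $n$th Wiener chaos, $\|X\|_r\le(r-1)^{n/2}\|X\|_2$; see Janson (1997), Theorem 5.10.

Let
$$u_0=\ell^4,\qquad u_1=L/\ell^2,\qquad h(t)=\frac{e^{iLt}}{2\pi(\frac12+it)},\qquad F_{u_0}(t)=\prod_{\log p\le u_0}\big(1+f(p)p^{-1/2-it}\big).$$
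Let $\beta$ be a Brownian motion independent of $F_{u_0}$, and define
$$G_{u,u'}(t)=\int_u^{u'}e^{-itv}\frac{d\beta(v)}{\sqrt v}-\frac12\int_u^{u'}e^{-2itv}\frac{dv}v,\qquad F_{u,u'}=e^{G_{u,u'}},\qquad F_u=F_{u_0}F_{u_0,u}.$$
We abbreviate $F=F_{u_1}$. Let $\mathcal F$ be generated by $F_{u_0}$ and the increments of $\beta$ on $[u_0,u_1]$.

For bounded real $\alpha$, each factor of $\mathbb E|F_{u_0}(t)|^\alpha$ is $1+O(1/p)$. Thus $1\lesssim\mathbb E|F_{u_0}(t)|^\alpha\lesssim1$, uniformly in $t$. A Gaussian computation gives
$$\begin{aligned}\log\mathbb E|F_{u,u'}(t)|^{2\alpha}|F_{u,u'}(s)|^{2\alpha'}=\int_u^{u'}\Big\{&\alpha^2+\alpha'^2+(\alpha^2-\alpha)\cos2tv+(\alpha'^2-\alpha')\cos2sv\\&+2\alpha\alpha'\big(\cos(t-s)v+\cos(t+s)v\big)\Big\}\frac{dv}v.\end{aligned} \tag{3.1}$$
For $y\ge0$,
$$\int_u^{u'}\cos(yv)\frac{dv}v=\log\Big(1+\frac{\min(u',1/y)}u\Big)+O(1), \tag{3.2}$$
and this integral is also $O(1/(yu))$.

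It follows that $\mathbb E|F_u(t)|^2\asymp u$ does not depend on $t$. With $\nu(t)=(1+\min(L,1/t))^{q\delta}$, for $t\ge0$ and $u_0\le u\le L$,
$$m_u(t):=\mathbb E|F_u(t)|^{2q}\lesssim u^{q^2}\nu(t),\qquad L^{\delta^2}\int_0^\infty\nu|h|^2\lesssim\mathcal N. \tag{3.3}$$
If $u=u_0$ or $|t-s|\le e/u$, then for bounded real $\alpha,\alpha'$,
$$\mathbb E|F_u(t)|^{2\alpha}|F_u(s)|^{2\alpha'}\lesssim\mathbb E|F_u(t)|^{2\alpha+2\alpha'}. \tag{3.4}$$
Indeed, in the second case, replacing $s$ by $t$ changes the expression in braces in (3.1) by $O(v/u)$.

Finally, let $H(t)$ be either $F(t)/(\frac12+it)$ or $F_{w,u_1}(t)$, where $u_0\le w\le u_1$. For the same reason, adding to $t$ an imaginary part of size at most $1/u_1$ increases $\|H(t)\|_{2q}$ by at most a factor $\ell^C$. Moving the segment of integration by $i\,\mathrm{sgn}(y)/u_1$, we obtain for real $|y|\ge u_1$ that
$$\Big\|\int_{t_1}^{t_2}H(t)e^{iyt}dt\Big\|_{2q}\lesssim\frac{\|H(t_1)\|_{2q}+\|H(t_2)\|_{2q}}{|y|}+(t_2-t_1)L^Ce^{-|y|/u_1}. \tag{3.5}$$

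For a bounded, compactly supported, $\mathcal F$-measurable function $g$, define
$$U(g)=\int(F_L-F)(t)\,g(t)\,dt.$$

**Lemma 3.1.** *There is $A_0=A_0(Q)$ such that, for $T\in[L^{A_0},2L^{A_0}]$, one can couple $f$ and $\beta$ so that*
$$\|S_x-U(h\mathbf 1_{[-T,T]})\|_{2Q}\ll1/L.$$

**Proof.** *Step 1.* Let $\mathcal P(t)=\prod_{p\le x}(1+f(p)p^{-1/2-it})$. By the truncated Perron formula, $S_x-\int_{-T}^T\mathcal Ph=\sum e_nf(n)$. The sum runs over the divisors $n$ of $\prod_{p\le x}p$, and
$$e_n\ll n^{-1/2}\min\{1,(T|\log(x/n)|)^{-1}\}.$$
Apply Bonami's inequality with $r=2Q$. The terms with $|\log(x/n)|>T^{-1/2}$ contribute $O(L^r/T)$ to the squared norm. By the Cauchy–Schwarz inequality, the others contribute $O(T^{-1/4}L^{r^2})$.

*Step 2.* The process $\tilde\beta(s)=\int_{u_0}^{u_0e^s}v^{-1/2}d\beta(v)$ is a standard Brownian motion. Realize the variables $f(p)p^{-1/2}$, for $\log p>u_0$, as its successive increments by Skorokhod's embedding. The durations of these increments are independent, with means $1/p$ and variances $O(p^{-2})$.

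By Kolmogorov's inequality and the prime number theorem, the total duration for $u_0<\log p\le u$ differs negligibly from $\log(u/u_0)$, uniformly in $u\le L$, outside an event of negligible probability. By the Brownian modulus of continuity, the same is true of
$$\sum_{u_0<\log p\le u}f(p)p^{-1/2}-\tilde\beta(\log(u/u_0)).$$
Inserting the weight $p^{-it}$ by partial summation costs a factor $O(TL)$. The quadratic terms $-\frac12\sum p^{-1-2it}$ of $\log\mathcal P$ differ negligibly from the deterministic part of $G_{u_0,L}$, and the higher terms are negligible.

Thus $\sup_{|t|\le T}|\mathcal P/F_L-1|$ is negligible outside an event of negligible probability. All fixed moments of $\mathcal P(t)$ and $F_L(t)$ are $L^{O(1)}$, so $\|\int_{-T}^T(\mathcal P-F_L)h\|_{2Q}$ is negligible.

*Step 3.* By (3.5), $\|\int_{-T}^TFh\|_{2Q}\ll L^C/T$. It remains to take $A_0$ large. $\square$

**Lemma 3.2.** *For $2\le r\le2Q$,*
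$$\mathbb E\big[|U(g)|^r\mid\mathcal F\big]^{2/r}\lesssim L^{-1}\int|Fg|^2.$$

**Proof.** Put $\hat g(v)=\int F(t)g(t)e^{-itv}dt$, so that $\int|\hat g|^2=2\pi\int|Fg|^2$. The variable $F_{u_1,L}(t)$ is a stochastic exponential. Expanding it in iterated integrals gives $U(g)=\sum_{n\ge1}U^{(n)}$, where $U^{(n)}$ lies conditionally in the $n$th chaos and
$$\mathbb E\big[|U^{(n)}|^2\mid\mathcal F\big]=\frac1{n!}\int_{[u_1,L]^n}|\hat g(v_1+\dots+v_n)|^2\prod_i\frac{dv_i}{v_i}\le\frac{(2k)^{n-1}}{n!\,u_1}\int|\hat g|^2. \tag{3.6}$$
By hypercontractivity and the Cauchy–Schwarz inequality, the left side of the lemma is at most a constant times $\sum_n(2r)^n\mathbb E[|U^{(n)}|^2\mid\mathcal F]$. This sum is $O(e^{4rk}u_1^{-1}\int|\hat g|^2)$. $\square$

For $D\subset[0,T]$, let
$$V(D)=L^{-1}\int_D|Fh|^2.$$
The first part of the next lemma controls the early terms of the perpetuity described in Section 1.

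**Lemma 3.3.** (i) *Let $q\le2$, $t\in[0,T]$, $0<d\le1$ and $D=\{s\in[0,T]:|s-t|\ge d\}$. Then*
$$\mathbb E\big[|F(t)|^2V(D)^\delta\big]\lesssim L\,\nu(t)\,d^{-\delta^2}.$$

(ii) *For every $q\le Q$ and every Borel set $D\subset[0,T]$, we have $\mathbb EV(D)^q\lesssim L^{\delta^2}\int_D\nu|h|^2$.*

**Proof.** Consider the scales $u^{(i)}=\min(u_0e^i,u_1)$. Divide $[0,T]$ into the following $O(\ell)$ *shells* $A$, each with an associated scale $u$:

- $\{|s-t|>1/u_0\}$, with $u=u_0$;
- $\{1/u^{(i)}<|s-t|\le1/u^{(i-1)}\}$, with $u=u^{(i)}$;
- $\{|s-t|\le1/u_1\}$, with $u=u_1$.

On each shell, (3.4) applies and $\int_A|h|^2\lesssim1/u$. Unless $u=u_1$, we also have $t+s\ge|t-s|\ge1/u$. Hence $\mathbb E|F_{u,u_1}(t)F_{u,u_1}(s)|^2\ll(L/u)^2$ by (3.1) and (3.2). By independence, for bounded real $\alpha$,
$$\mathbb E\big[|F(t)|^2|F_u(t)|^{2\alpha-2}V(A)\big]\lesssim Lu^{-3}\,\mathbb E|F_u(t)|^{2\alpha+2}. \tag{3.7}$$
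For $\delta\le1$, Hölder's inequality now gives
$$\begin{aligned}\mathbb E\big[|F(t)|^2V(A)^\delta\big]&\le\mathbb E\big[|F(t)|^2|F_u(t)|^{2\delta-2}V(A)\big]^\delta\;\mathbb E\big[|F(t)|^2|F_u(t)|^{2\delta}\big]^{1-\delta}\\&\lesssim L\,u^{-1-2\delta}m_u(t)\lesssim L\,\nu(t)\,u^{\delta^2}.\end{aligned}$$
A shell that meets $\{|s-t|\ge d\}$ has $u\lesssim1/d$, so summation proves (i). Summing over all shells and using
$$\mathbb EV(D)^q=L^{-1}\int_D|h(t)|^2\,\mathbb E\big[|F(t)|^2V(D)^\delta\big]dt$$
proves (ii) for $q\le2$.

For $q>2$, a dyadic decomposition into $O(\ell)$ pieces allows us to assume that $D\subset[0,1/L]$ or $D\subset[\tau,2\tau]$ for some $\tau$. Let $t\in D$ and $s\in A\cap D$. Then either $u=u_1$ or $s\ge|s-t|\ge1/u$. Therefore $\mathbb E|F(t)|^2|F(s)|^{2\delta}\lesssim m_u(t)(L/u)^{1+\delta^2}$. By Jensen's inequality,
$$\mathbb E\big[|F(t)|^2V(A\cap D)^\delta\big]\lesssim(Lu)^{-\delta}m_u(t)(L/u)^{1+\delta^2}\lesssim L^{1+\delta^2}\nu(t),$$
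and (ii) follows as before. $\square$

For a finite family $\mathbf Z=(Z_j)$ of real random variables, write
$$\|\mathbf Z\|_{2q}^{2q}=\sum_j\mathbb E|Z_j|^{2q},\qquad P_{\mathbf Z}(a)=\sum_j\mathbb P\{|Z_j|>e^a\}.$$
By Markov's inequality, any two such families satisfy
$$P_{\mathbf Z}(a)\le P_{\mathbf Z'}(a-1/\ell)+\ell^Ce^{-2qa}\|\mathbf Z-\mathbf Z'\|_{2q}^{2q}. \tag{3.8}$$
Given a random index $j^*$, let $\mathbf S=(S_x\mathbf 1_{\{j=j^*\}})_j$. Then $P_{\mathbf S}(a)=\mathbb P\{|S_x|>e^a\}$ and $\|\mathbf S\|_{2q}=\|S_x\|_{2q}$.

Let $1/L\le d\le d_0\le1$. Cut $[0,T]$ into the *windows* $I_0=[0,d_0]$ and $I_1,I_2,\dots$ of length $d$, choosing $T$ to be an endpoint. Let $t_j$ be the left endpoint of $I_j$, and set
$$U_j=U(h\mathbf 1_{I_j}),\qquad Z_j=2\,\mathrm{Re}\,U_j.$$
By conjugate symmetry, $\sum_jZ_j=U(h\mathbf 1_{[-T,T]})$. For any set $\mathcal J$ of indices, Lemmas 3.2 and 3.3 give
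$$\sum_{j\in\mathcal J}\mathbb E|U_j|^{2q}\lesssim L^{\delta^2}\int_{\bigcup_{j\in\mathcal J}I_j}\nu|h|^2. \tag{3.9}$$

We now show that one window dominates, and that the small scales can be frozen on it.

**Lemma 3.4.** (i) *Let $q\le7/4$, and let $j^*$ be the first index maximizing $V(I_j)$. Then*
$$\|\mathbf S-\mathbf Z\|_{2q}^{2q}\lesssim(dL)^{-\delta^2}\mathcal N.$$

(ii) *Let $q\le Q$. Suppose that $w_j\in[u_0,u_1]$ and $w_j|I_j|\le\varepsilon\le\ell^{-2}$ for every $j$, and put*
$$\widetilde U_j=\frac{F_{w_j}(t_j)}{2\pi(\frac12+it_j)}\int_{I_j}\big(F_{w_j,L}-F_{w_j,u_1}\big)(t)\,e^{iLt}dt.$$
*Then $\sum_j\mathbb E|U_j-\widetilde U_j|^{2q}\lesssim\varepsilon^2\mathcal N$.*

**Proof.** (i) Let $V_j=V(I_j)$ and $V=\sum V_j$. Since $j^*$ is $\mathcal F$-measurable, Lemma 3.2 bounds both $\mathbb E|\sum_{j\ne j^*}Z_j|^{2q}$ and $\mathbb E\sum_{j\ne j^*}|Z_j|^{2q}$ by $\ell^C\,\mathbb E(V-V_{j^*})^q$. By the choice of $j^*$,
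$$(V-V_{j^*})^q\le\sum_jV_j(V-V_j)^\delta.$$
Let $d(t)$ be the distance from $t$ to the windows not containing it. By Lemma 3.3(i), the expectation of the right side is $\lesssim\int_0^T\nu|h|^2d(t)^{-\delta^2}dt$.

The function $\nu|h|^2$ varies by a bounded factor on $[d_0/2,d_0]$ and on each $I_j$ with $j\ge1$. Also $d(t)\ge d/2$ on $[0,d_0/2]$, and $\delta^2\le9/16$. The integral is therefore $O(d^{-\delta^2}\int\nu|h|^2)$. Now use (3.3) and Lemma 3.1.

(ii) We have $\widetilde U_j=U(h\rho_j\mathbf 1_{I_j})$, where
$$\rho_j(t)=\frac{F_{w_j}(t_j)(\frac12+it)}{F_{w_j}(t)(\frac12+it_j)}.$$
Khintchine's inequality and its Gaussian analog give $\|(\log F_w)'(t)\|_r\ll w\sqrt r$ for all $r\ge2$. Taking $r=\ell^2$, we find that $\sup_{I_j}|\rho_j-1|\ll\ell\varepsilon$ outside an event in $\mathcal F$ of negligible probability. These exceptional events contribute negligibly, since the number of windows and all fixed moments are $L^{O(1)}$. On their complements, apply Lemma 3.2, Lemma 3.3(ii) and (3.3). $\square$

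### 3.2 The moderate deviation estimate

**Proof of Theorem 2.1.** Set
$$K=k^{5/4}(1+a^2/\ell),\qquad\Delta=k^{1/4}K,\qquad J=a^2/K.$$
In the range of the theorem,
$$K\Delta=o(a),\qquad K=o(J),\qquad J=o(\ell),\qquad a\Delta=o(\ell).$$
Let $\mathcal E$ denote any quantity that is $O(\ell^Ce^{-cK})$. Then $\mathcal E=o(\ell^{-1}e^{-a^2/\ell})$. Put
$$\Psi(v)=e^{2v}\,\mathbb P\{|S_x|>e^v\}.$$
We show that $\Psi$ is nearly constant on $[a-\Delta,a+\Delta]$, and then compute its average there.

***Step 1.*** We claim that, uniformly for $|b|\le\Delta$,
$$\Psi(a+b)=(1+o(1))\Psi(a)+\mathcal E. \tag{3.10}$$
Take $d=d_0=e^{-2J}$ and $w_j=e^J$, and let $\widetilde Z_j=2\,\mathrm{Re}\,\widetilde U_j$.

Apply Lemma 3.4(i) with $q=1+K/(2a)$. Then $\|\mathbf S-\mathbf Z\|_{2q}^{2q}\lesssim e^{K/2}$, while $e^{-2qv}\ll e^{-2v-K}$ for $|v-a|\le2\Delta$. Lemma 3.4(ii) with $q=1$ gives $\|\mathbf Z-\widetilde{\mathbf Z}\|_2^2\lesssim e^{-2J}$. By (3.8), used in both directions, it suffices to prove (3.10) for $|b|\le2\Delta$ with $e^{2v}P_{\widetilde{\mathbf Z}}(v)$ in place of $\Psi(v)$. By (3.9) with $q=1$, the windows with $t_j<e^{-K}$ contribute $\mathcal E$ to this function.

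For any other window, write $\widetilde U_j=e^GY$, where $G=G_{u_0,e^J}(t_j)$ and $Y$ is independent of $G$. As a vector in $\mathbb R^2$, $G$ is Gaussian with covariance $\frac J2\mathrm{Id}+O(K)$. Let $\psi$ be its density after biasing by $|e^G|^2$. This is a Gaussian density with the same covariance and some mean $\mu^*$. A change of variables gives
$$e^{2(a+b)}\mathbb P\{|\widetilde Z_j|>e^{a+b}\}=\mathbb E|e^G|^2\;\mathbb E\int_{\mathbb C}e^{2a-2\,\mathrm{Re}\,g}\,\mathbf 1_{\{|2\,\mathrm{Re}(e^gY)|>e^a\}}\,\psi(g+b)\,dg.$$
If $|g-\mu^*|\le a$, then
$$\psi(g+b)/\psi(g)=\exp\{O(a\Delta/J)\}=1+o(1).$$
The remaining $g$ have mass $O(e^{-ca^2/J})=O(e^{-cK})$ under $\psi(\cdot+b)$. The factor multiplying $\psi$ is at most $4|Y|^2$, so they contribute $O(e^{-cK}\mathbb E|\widetilde U_j|^2)$. Since $\sum_j\mathbb E|\widetilde U_j|^2\lesssim1$, summation over $j$ proves (3.10).

Integration by parts now yields
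$$\begin{aligned}\mathbb E\big[S_x^2;\ e^{a-\Delta}<|S_x|\le e^{a+\Delta}\big]&=\Psi(a-\Delta)-\Psi(a+\Delta)+2\int_{a-\Delta}^{a+\Delta}\Psi\\&=(1+o(1))\,4\Delta\Psi(a)+\mathcal E.\end{aligned} \tag{3.11}$$

***Step 2.*** We express the left side of (3.11) through the Euler product. Let $U=U(h\mathbf 1_{[-T,T]})$, and for $u_0\le u\le u_1$ let
$$\widehat V_u=\int_0^T|F_uh|^2\Big/\mathbb E\int_0^T|F_uh|^2,\qquad\widehat V=\widehat V_{u_1}.$$

**Assertion.** *We have $\mathbb E[U^2\mid\mathcal F]=(6/\pi^2+o(1))\widehat V+\mathcal R$, where the $o(1)$ is uniform over the sample space and $\mathbb E|\mathcal R|\ll1/L$.*

**Proof of the Assertion.** Let $\varepsilon=u_1/L$. Let $\Sigma_\varepsilon$ be the sum of the points of a Poisson process with intensity $dv/v$ on $[\varepsilon,1]$, and let $\pi_\varepsilon$ be its density on $(0,\infty)$. Summing the identity in (3.6), with $g=h\mathbf 1_{[-T,T]}$, gives
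$$\mathbb E[U^2\mid\mathcal F]=u_1^{-1}\int|\hat g(v)|^2\,\pi_\varepsilon(v/L)\,dv.$$
Size-biasing shows that
$$s\,\pi_\varepsilon(s)=\mathbb P\{s-1\le\Sigma_\varepsilon\le s-\varepsilon\}.$$
Thus $\pi_\varepsilon\le1/\varepsilon$. The limit $\Sigma_0$ has the Dickman law, which is continuous. Hence $\pi_\varepsilon(s)\to\mathbb P\{\Sigma_0\le1\}>0$ as $\varepsilon\to0$ and $s\to1$.

By (3.5) with $y=L-v$, the integral of $\mathbb E|\hat g(v)|^2$ over $|v-L|>L/\sqrt\ell$ is $O(1/L)$, provided that $A_0$ is large. Plancherel's theorem now gives the assertion with some deterministic coefficient in place of $6/\pi^2$. Taking expectations identifies this coefficient, because $\mathbb EU^2=\mathbb ES_x^2+o(1)\to6/\pi^2$. $\square$

Clearly $\mathbb E[S_x^2;\ S_x^2<e^{-K}\widehat V]\le e^{-K}$. By Lemmas 3.1 and 3.2,
$$\mathbb E[S_x^2;\ S_x^2>e^K\widehat V]\ll e^{-K}\,\mathbb E[U^4/\widehat V]+L^{-2}=\mathcal E.$$
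Let $d\mathbb P^*=\widehat V\,d\mathbb P$. By the Assertion, the left side of (3.11) lies between the two quantities
$$\big(6/\pi^2+o(1)\big)\,\mathbb P^*\big\{|\log\widehat V-2a|\le2\Delta\pm2K\big\}+\mathcal E. \tag{3.12}$$

***Step 3.*** It remains to find the law of $\log\widehat V$ under $\mathbb P^*$. To construct $\mathbb P^*$, choose $t\in[0,T]$ with density proportional to $|h|^2$, and then bias $\mathbb P$ by $|F(t)|^2$. Call the biased law $\mathbb P_t^*$. With probability $1-\mathcal E$ we have $e^{-K}\le t\le e^K$, and we consider only such $t$.

Under $\mathbb P_t^*$, Girsanov's theorem gives $d\beta=d\beta^*+2\cos(tv)v^{-1/2}dv$ on $[u_0,u_1]$, where $\beta^*$ is a Brownian motion. Hence
$$W_u:=\log\frac{|F_u(t)|^2}{u^2}=W_{u_0}+M_u+\int_{u_0}^u\cos(2tv)\frac{dv}v,\qquad M_u=\int_{u_0}^u2\cos(tv)\frac{d\beta^*(v)}{\sqrt v}.$$
The deterministic integral is $O(K)$, and $|W_{u_0}|\le K$ with probability $1-\mathcal E$. Moreover, $M$ is a Brownian motion run for the deterministic time $2\ell+O(K)$.

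We claim that, with probability $1-\mathcal E$,
$$\log\widehat V=\max_{u_0\le u\le u_1}M_u+O(K). \tag{3.13}$$
For the upper bound, (3.7) with $\alpha=0$ shows that $\mathbb E_t^*[V(A)e^{-W_u}]\lesssim1$ for each shell $A$. Now sum over the shells and apply Markov's inequality, noting that $\widehat V\lesssim V([0,T])$.

For the lower bound, fix $u=u^{(i)}$. First,
$$\mathbb P^*\{\widehat V<e^{-K}\widehat V_u\}\le e^{-K}\mathbb E\widehat V_u=e^{-K}.$$
Second, $\widehat V_u\gg e^{-2K}u^{-1}\int_t^{t+1/u}|F_u|^2$. Jensen's inequality and (3.4) therefore give
$$\mathbb E_t^*\big[e^{W_u}/\widehat V_u\big]\ll e^{2K}u\int_t^{t+1/u}\mathbb E_t^*\Big|\frac{F_u(t)}{F_u(s)}\Big|^2ds\lesssim e^{2K}.$$
Third, the oscillation of $M$ between consecutive scales exceeds $K$ with probability $O(e^{-cK^2})$. A union bound over the $O(\ell)$ scales proves (3.13).

By the reflection principle, $\max M$ is distributed as the absolute value of a centered normal variable of variance $2\ell+O(K)$. On $[2a-3\Delta,2a+3\Delta]$ its density is $(1+o(1))(\pi\ell)^{-1/2}e^{-a^2/\ell}$. Since $K=o(\Delta)$, both quantities in (3.12) equal
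$$(1+o(1))\,\frac6{\pi^2}\,\frac{4\Delta}{\sqrt{\pi\ell}}\,e^{-a^2/\ell}.$$
Comparison with (3.11) completes the proof. $\square$

## 4 Proof of Theorems 2.2, 2.3 and 2.4

### 4.1 The contribution of a single window

We now make the cut much later, so that the factor following it has a law that does not depend on $x$. Let $\mathcal W$ be a complex Brownian motion with $\mathbb E|\mathcal W(1)|^2=1$, and define
$$\mathcal Y_B=\frac1{2\pi}\int_0^B\exp\Big\{iv+\int_{B^{-2}}^1e^{-ivu}\frac{d\mathcal W(u)}{\sqrt u}\Big\}dv,\qquad\mathcal Y_B^0=\frac1{2\pi}\int_{-B}^Be^{iv}F_{B^{-2},1}(v)\,dv.$$
All fixed moments of these variables are $B^{O(1)}$.

Throughout this section, $\delta\ge\frac12\ell^{-2/5}$ and $N$ is a large absolute constant. We call $B$ *admissible* if
$$\delta^{-2}k^{3/2}\le\log B\le\ell/(4N).$$
Put $B_0=B^N$, and use the windows and scales given by
$$d=B/L,\qquad d_0=B_0/L,\qquad w_0=L/B_0^2,\qquad w_j=w:=L/B^2\quad(j\ge1).$$
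Choose $j^*$ as in Lemma 3.4 if $q\le7/4$, and let $j^*=0$ otherwise.

**Lemma 4.1.** *For admissible $B$, there is a family $\mathbf Z^*$ such that*
$$\|\mathbf S-\mathbf Z^*\|_{2q}^{2q}+\|\mathbf Z-\mathbf Z^*\|_{2q}^{2q}\lesssim e^{-ck^{3/2}}\mathcal N. \tag{4.1}$$
*Here $Z_0^*=2L^{-1}F_{w_0}(0)Y_0$, where $Y_0$ is a copy of $\mathcal Y_{B_0}^0$ independent of $F_{w_0}$. For $j\ge1$, we have $Z_j^*=0$ if $q>7/4$. Otherwise*
$$Z_j^*=\frac2L\,\mathrm{Re}\Big(\frac{e^{iLt_j}F_w(t_j)}{\frac12+it_j}\,Y_j\Big),$$
*where $Y_j$ is a copy of $\mathcal Y_B$ independent of $F_w$.*

**Proof.** *Step 1.* If $q\le7/4$, Lemma 3.4(i) gives $\|\mathbf S-\mathbf Z\|_{2q}^{2q}\lesssim B^{-\delta^2}\mathcal N$. If $q>7/4$, Lemmas 3.1–3.3 bound both $\mathbb E|S_x-Z_0|^{2q}$ and $\sum_{j\ge1}\mathbb E|Z_j|^{2q}$ by $\ell^CB_0^{1-q\delta}\mathcal N$, and here $q\delta\ge21/16$. In either case, Lemma 3.4(ii) replaces $U_j$ by $\widetilde U_j$ at a cost $\lesssim B^{-2}\mathcal N$.

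*Step 2.* We delete the term $F_{w_j,u_1}$ from $\widetilde U_j$, using (3.5) with $y=L$. For $j=0$ we first take twice the real part, which gives an integral over $[-d_0,d_0]$. Thus only the endpoints $\pm t_j$ with $j\ge1$, and $T$, occur. By (3.1) and independence, the total cost is
$$\lesssim L^{q^2-2q}\sum_{j\ge1}\nu(t_j)|h(t_j)|^2\lesssim B^{-1}\mathcal N. \tag{4.2}$$
Brownian scaling now gives the stated form of $Z_0^*$. For $j\ge1$ it gives the stated form with $Y_j$ replaced by
$$Y_j'=\frac1{2\pi}\int_0^B\exp\{iv+G_{w,L}(t_j+v/L)\}\,dv.$$

*Step 3.* Let $q\le7/4$, $j\ge1$ and $n=t_jL\ge B_0$. With $\beta'(u)=L^{-1/2}\beta(Lu)$ and $X(u)=\int_{B^{-2}}^ue^{-inr}d\beta'(r)$,
$$G_{w,L}(t_j+v/L)=\int_{B^{-2}}^1e^{-ivu}u^{-1/2}dX(u)+O(B^2/n).$$
The increments of $X$ over consecutive intervals of length $\pi/n$ are independent circular Gaussian variables of variance $\pi/n$. Interpolating with independent bridges, we obtain a complex Brownian motion that is independent of $F_w$ and differs from $X(u)$ by $O(n^{-1/2})$ in every fixed moment norm.

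Let $Y_j$ be the corresponding copy of $\mathcal Y_B$. After an integration by parts, the exponents in $Y_j'$ and $Y_j$ differ by $O(B^2n^{-1/2})$ in every such norm. Thus
$$\|Y_j'-Y_j\|_{2q}\ll B^CB_0^{-1/2}\le1$$
if $N$ is large. The cost of this last replacement is again bounded by (4.2). $\square$

We next describe the law of $Z_j^*$ for $j\ge1$ and $q\le7/4$. Since $t_jw\ge B$, the imaginary part of $G_{u_0,w}(t_j)$ has variance at least $\frac12\log B-O(1)$. Its covariance with the real part is $O(1)$, and the real part has variance of order $\ell$. Conditionally on the real part, the imaginary part modulo $2\pi$ therefore has density $(1+O(B^{-1/4}))/2\pi$.

It follows that, up to a factor $1+O(1/\ell)$, the law of $|Z_j^*|$ is that of $e^{\Gamma_j}R_j$, where
$$\Gamma_j=\mathrm{Re}\,G_{u_0,w}(t_j),\qquad R_j=\frac{2|\cos\Theta|\,|F_{u_0}(t_j)|\,|\mathcal Y_B|}{L\,|\frac12+it_j|}. \tag{4.3}$$
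Here $\Theta$ is uniform on $[0,2\pi]$ and all the factors are independent. For $j=0$ the same product form is exact, with $\Gamma_0=G_{u_0,w_0}(0)$ and $R_0=2L^{-1}F_{u_0}(0)|\mathcal Y^0_{B_0}|$.

To compute moments, define
$$\mathfrak b_q(t)=\prod_p\Big(1-\frac1p\Big)^{q^2}\big|1-p^{-1-2it}\big|^{q\delta}\;\mathbb E\big|1+f(p)p^{-1/2-it}\big|^{2q}.$$
The expectation equals $1+p^{-1}(q^2+q\delta\cos(2t\log p))+O(p^{-2})$. Hence $\mathfrak b_q\asymp1$, and $\mathfrak b_q$ is Lipschitz. Let $\gamma$ be Euler's constant. By (3.1) and the prime number theorem, up to negligible relative errors,
$$m_u(0)=(e^\gamma u)^{q(2q-1)}\mathfrak b_q(0),$$
$$m_u(t)=(e^\gamma u)^{q^2}|\zeta(1+2it)|^{q\delta}\,\mathfrak b_q(t)\Big(1+O\Big(\frac1{tu}\Big)\Big),\qquad 1/u\le t\le T.$$
Also $(\log m_w)'\ll w$, so $m_w$ is constant on $I_j$ up to a factor $1+O(1/B)$. Set
$$\varpi_q(t)=\mathbb E|2\cos\Theta|^{2q}\;e^{\gamma q^2}\,\frac{|\zeta(1+2it)|^{q\delta}\,\mathfrak b_q(t)}{(\frac14+t^2)^q},\qquad\kappa(q,B)=\frac{\mathbb E|\mathcal Y_B|^{2q}}{B^{1+2q^2}},$$
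$$\kappa_0(q,B)=4^qe^{\gamma q(2q-1)}\,\mathfrak b_q(0)\,\frac{\mathbb E|\mathcal Y_B^0|^{2q}}{B^{2q(2q-1)}}.$$
We conclude that
$$\mathbb E|Z_0^*|^{2q}=(1+O(1/\ell))\,\kappa_0(q,B_0)\,L^{q(2q-3)}, \tag{4.4}$$
$$\mathbb E|Z_j^*|^{2q}=(1+O(1/\ell))\,\kappa(q,B)\,L^{\delta^2}\int_{I_j}\varpi_q\qquad(j\ge1,\ q\le7/4). \tag{4.5}$$
Furthermore, by (2.1), (4.1) and Minkowski's inequality,
$$\mathbb E|S_x|^{2q}=\sum_j\mathbb E|Z_j^*|^{2q}+O(\mathcal N/\ell). \tag{4.6}$$
Note that $\varpi_q(t)\asymp t^{-q\delta}$ on $(0,1]$ and $\varpi_q(t)\ll t^{-3/2}$ on $[1,\infty)$. Also, $q\delta-1$ has the sign and the order of magnitude of $q-q_0$. At $q=q_0$, we have $\varpi_{q_0}(t)=c_*t^{-1}(1+O(t))$ on $(0,1]$, for a constant $c_*>0$.

**Lemma 4.2.** *The limits (2.2) exist. In addition:*

(i) *If $|q-q_0|\ge\ell^{-1/2}$, then $\mathbb E|S_x|^{2q}=(1+O(1/\ell))\,\mathcal C(q)\,\mathcal N$.*

(ii) *If $q\le8/5$ and $B$ is admissible, then $\kappa(q,B)\ll1$.*

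(iii) *For large $B$, $\kappa_0(q_0,B_0)\ll\log B$. If $B$ is admissible for $q_0$ and $\log B=o(\ell)$, then $c_*\kappa(q_0,B)=\mathcal C(q_0)+o(1)$.*

**Proof.** Suppose that $q\le q_0-\ell^{-1/2}$. By (3.9) and (4.1), the term $j=0$ in (4.6) is $O(\mathcal N/\ell)$. The part of $\int_0^\infty\varpi_q$ outside $[d_0,T]$ has relative size $O(e^{-c\sqrt\ell})$. Since $\mathbb E|S_x|^{2q}\gg\mathcal N$ by (2.1),
$$\mathbb E|S_x|^{2q}/\mathcal N=(1+O(1/\ell))\,\kappa(q,B)\int_0^\infty\varpi_q. \tag{4.7}$$
Together with (2.1), this proves (ii).

Suppose instead that $q\ge q_0+\ell^{-1/2}$ and $\log B\ge\ell/(8N)$. By (3.9) and (4.1), the terms $j\ge1$ contribute at most
$$\ell^C\big(B_0^{1-q\delta}+e^{-ck^{3/2}}\big)\mathcal N=O(\mathcal N/\ell).$$
Thus
$$\mathbb E|S_x|^{2q}/\mathcal N=(1+O(1/\ell))\,\kappa_0(q,B_0). \tag{4.8}$$

Now take $\log B=\ell/(4N)$. This same $B$ can be used in (4.7) or (4.8) for every $x'$ with $\ell\le\log\log x'\le2\ell$. The normalized moments at $x$ and $x'$ therefore have ratio $1+O(1/\ell)$. Iterating along $\ell,2\ell,4\ell,\dots$ proves the existence of $\mathcal C(q)$ for $q\ne q_0$, and (i).

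Finally, let $q=q_0$. Then $\int_{d_0}^T\varpi_q=c_*\ell+O(\log B)$. Given $B$, choose $x$ with $\log B=\ell/(4N)$. All terms of the sum in (4.6) are nonnegative, so (2.1) gives $\kappa(q_0,B)\ll1$ and $\kappa_0(q_0,B_0)\ll\log B$. These bounds do not involve $x$. For any $x$ and any admissible $B$, (4.6) therefore becomes
$$\frac{\mathbb E|S_x|^{2q_0}}{\ell L^{2-q_0}}=c_*\kappa(q_0,B)+O\Big(\frac{\log B}\ell\Big).$$
Taking $\log B=\sqrt\ell$ and iterating as before shows that the left side converges. The same identity then gives (iii). $\square$

### 4.2 The tail estimates

The next lemma is the counterpart of the conditional application of Petrov's estimate in Buraczewski et al. (2016). Let $\phi_v$ be the centered normal density of variance $v$. Put $s_0=\ell$, and $s_j=\log^+(1/t_j)$ for $j\ge1$.

**Lemma 4.3.** *Let $\delta\ge\ell^{-2/5}$ and $\log B=\delta^{-2}k^2$. Uniformly in $q\le Q$ and in $a$,*
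$$\mathbb P\{|S_x|>e^a\}=\frac{e^{-2qa}}{2q}\Big\{(1+o(1))\sum_j\mathbb E|Z_j^*|^{2q}\,\phi_{(\ell+s_j)/2}\big(a-\delta\ell-(q-\tfrac12)s_j\big)+O\Big(\frac{\mathcal N}\ell\Big)\Big\}.$$

**Proof.** *Step 1.* By (3.8) and (4.1), it suffices to obtain the right side for $P_{\mathbf Z^*}(a')$, where $|a'-a|\le1/\ell$. Consider the windows with $t_j>\exp(\ell^{1/4})$, and also the window $j=0$ if $q\le3/2$. By (3.9) and (4.1), their total $2q$th moment is $O(\mathcal N/\ell)$. By Markov's inequality, they may be omitted on both sides.

For each remaining nonzero $Z_j^*$, use the representation $e^\Gamma R$ of (4.3). Let $\mu$ and $\sigma^2$ be the mean and variance of $\Gamma$. Completing the square, conditionally on $R$, gives
$$\mathbb P\{e^\Gamma R>e^{a'}\}=\frac{e^{-2qa'}}{2q}\;\mathbb Ee^{2q\Gamma}\;\mathbb E\big[R^{2q}\,\phi_{\sigma^2}(a'+\xi-\log R-\mu-2q\sigma^2)\big], \tag{4.9}$$
where $\xi$ is an independent exponential variable of rate $2q$. By (3.2), $\sigma^2=(\ell+s_j)/2+O(\log B)$. For $j\ge1$,
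$$\mu+2q\sigma^2=q(\ell-2\log B)+(q-\tfrac12)s_j+O(k).$$
For $j=0$ this holds with error $O(\log B)$. In that case $q>3/2$, so the error is $O(k^2)$.

*Step 2.* We show that, at a total cost $O(\mathcal N/\ell)$ inside the braces, one may assume that
$$\xi\le\ell^{1/4},\qquad\log R=-\ell+2q\log B+O(\ell^{9/20}). \tag{4.10}$$
After biasing by $R^{2q}$, each of $\xi$, $|\log|\cos\Theta||$ and $|\log|F_{u_0}(t_j)||$ exceeds $\ell^{1/4}$ with probability $\lesssim e^{-c\ell^{1/4}}$. This is sufficient, since $\sum_j\mathbb E|Z_j^*|^{2q}\ll\ell\mathcal N$.

If $q>3/2$, then $\log B\ll k^2$ and the moments of $\mathcal Y_B$ and $\mathcal Y^0_{B_0}$ are $B^{O(1)}$. The event that the logarithm of either modulus exceeds $\ell^{9/20}$ in absolute value thus contributes $O(B^Ce^{-\ell^{9/20}})$ to the corresponding $2q$th moment. This is again sufficient.

If $q\le3/2$, let $\eta=\delta/k$, so that $B^{\eta^2}=e$. The number $B$ is admissible for $q\pm\eta$. By Markov's inequality and Lemma 4.2(ii),
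$$\begin{aligned}\mathbb E\Big[|\mathcal Y_B|^{2q};\ \big|\log|\mathcal Y_B|-2q\log B\big|>\ell^{9/20}\Big]&\le e^{-2\eta\ell^{9/20}}\sum_\pm B^{\mp4q\eta}\,\mathbb E|\mathcal Y_B|^{2q\pm2\eta}\\&\ll e^{-\ell^{1/20}/k}\,B^{1+2q^2}.\end{aligned}$$
In view of (4.5), this justifies (4.10).

*Step 3.* Under (4.10), the argument of $\phi_{\sigma^2}$ in (4.9) is $y+O(\ell^{9/20})$, where $y=a-\delta\ell-(q-\frac12)s_j$. Recall that $\log B\le\ell^{4/5}k^2$. If $|y|\le k\sqrt\ell$, the density therefore equals $(1+o(1))\phi_{(\ell+s_j)/2}(y)$. Otherwise both densities are $O(\ell^{-3})$. Summing over $j$ proves the lemma. $\square$

**Proof of Theorem 2.2.** Apply Lemma 4.3 with $q=1+\theta$, so that $a=\delta\ell$. As in the proof of Lemma 4.2, the window $j=0$ has moment $O(\mathcal N/\ell)$. By (4.5), the other weights $\mathbb E|Z_j^*|^{2q}$ are proportional to $\int_{I_j}\varpi_q$, up to factors $1+o(1)$.

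In the variable $s=\log(1/t)\ge0$, the measure $\varpi_q(t)\,dt$ is comparable to $e^{-(1-q\delta)s}ds$. Since $(1-q\delta)\sqrt\ell\to\infty$, all but a proportion $o(1)$ of the weight lies on windows with $s_j=o(\sqrt\ell)$. There the normal density is $(1+o(1))/\sqrt{\pi\ell}$, and it is $O(\ell^{-1/2})$ everywhere.

By (4.6) and Lemma 4.2(i), the sum in Lemma 4.3 is therefore $(1+o(1))\,\mathcal C(q)\mathcal N/\sqrt{\pi\ell}$. Since $\mathcal C(q)\gg1$ and $e^{-2qa}\mathcal N=\lambda^{-2}e^{-a^2/\ell}$, we obtain (2.4).

At $a=\ell^{3/5}$, both (2.3) and (2.4) apply. Hence $\mathcal C(1+\ell^{-2/5})\to12/\pi^2$ as $x\to\infty$. As $x$ runs over the reals, $1+\ell^{-2/5}$ takes every value sufficiently close to $1$ from above. This proves the last assertions of the theorem. $\square$

**Proof of Theorem 2.3.** Apply Lemma 4.3 with $q=q_0$. Then $\delta=\theta_1$, $q-\frac12=\sqrt5/2$ and $\log B\asymp k^2$. By (4.4) and Lemma 4.2(iii), the window $j=0$ contributes $O(k^2\ell^{-1/2}\mathcal N)$ to the sum. The windows with $t_j\ge1$ contribute $O(\ell^{-1/2}\mathcal N)$.

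On the other windows, $\varpi_{q_0}(t)\,dt=c_*(1+O(e^{-s}))\,ds$, where $0\le s\le\ell-\log B_0$. Extending this range to $[0,\ell]$ costs $O(k^2\ell^{-1/2}\mathcal N)$. By (4.5) and Lemma 4.2(iii),
$$\mathbb P\{|S_x|>\lambda\}=\frac{\lambda^{-2q_0}L^{2-q_0}}{2q_0}\Big\{\mathcal C(q_0)\int_0^\ell\phi_{(\ell+s)/2}\Big(a-\theta_1\ell-\frac{\sqrt5}2s\Big)ds+o(1)\Big\}.$$
Put
$$\sigma_s^2=\frac{\ell+s}2,\qquad y(s)=\frac{a-\theta_1\ell-\sqrt5\,s/2}{\sigma_s}.$$
Then $y'=-\sqrt5/(2\sigma_s)+O(|y|/\ell)$, so the integral equals
$$\frac2{\sqrt5}\big\{\Phi(y(0))-\Phi(y(\ell))\big\}+O(\ell^{-1/2}).$$
Since $\theta_1+\sqrt5/2=\theta_2$, the difference in braces is the one in the theorem. It is bounded away from zero in the stated range, and the result follows. $\square$

**Proof of Theorem 2.4.** Apply Lemma 4.3 with $q=(2\theta+3)/4$. The argument of the normal density is then $(q-\frac12)(\ell-s_j)$.

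If $q>7/4$, only $j=0$ occurs. If $q\le7/4$, the weights with $j\ge1$ are governed by $\varpi_q(t)\,dt$, which is comparable to $e^{(q\delta-1)s}ds$ on $0\le s\le\ell-\log B_0$. Here $(q\delta-1)\sqrt\ell\to\infty$ and $\log B_0\ll k^2$.

In either case, all but a proportion $o(1)$ of the total weight lies on windows with $\ell-s_j=o(\sqrt\ell)$. On these, the density is $(1+o(1))/\sqrt{2\pi\ell}$. By (4.6) and Lemma 4.2(i),
$$\mathbb P\{|S_x|>\lambda\}=\frac{\mathcal C(q)}{2q\sqrt{2\pi\ell}}\;e^{-2qa}L^{q(2q-3)}\,(1+o(1)).$$
Since $a=(2q-\frac32)\ell$, we have $e^{-2qa}L^{q(2q-3)}=L^{-2q^2}$. $\square$
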